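\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\grM}{\mathfrak M}\newcommand{\grN}{\mathfrak N}\newcommand{\grK}{\mathfrak K}
\newcommand{\PP}{\mathsf P}\newcommand{\EE}{\mathsf E}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\Z}{\mathbb Z}\newcommand{\eps}{\varepsilon}
\newcommand{\lsim}{\lessapprox}

\begin{document}
\title{Seventeen fourth powers of sums of three cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every sufficiently large integer is a sum of $17$ fourth powers, and a sum of $10$ cubes, of integers that are sums of three positive cubes. The previous bounds were $57$ and $17$. Since $16$ fourth powers are needed even for unrestricted variables, the first result is within one of the truth.
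\end{abstract}
\maketitle

\section{Introduction}
Let $G(k)$ be the least $s$ for which the equation
\begin{equation}\label{war}
n=x_1^k+\dots+x_s^k
\end{equation}
is soluble in positive integers for all large $n$. Write $\mathscr C$ for the set of sums of three positive cubes, and define $G_3(k)$ in the same way with $x_i\in\mathscr C$. Davenport \cite{Dav} proved that $G(4)=16$. The question addressed here is how much of his theorem survives the restriction to $\mathscr C$.

The difficulty is that $\mathscr C$ is not known to contain even $N^{1-\eps}$ integers up to $N$; Wooley \cite{Woo15} obtained the lower bound $N^{0.91709477}$. The usual mean value estimates therefore lose a power of $N$ with every variable. The function $G_3(k)$ was studied by Pliego \cite{Pli1,Pli2}, who proved in \cite{Pli2} that $G_3(3)\le17$ and $G_3(4)\le57$. To our knowledge these bounds have not been improved. The recent progress on Waring's problem by Chow and Dietmann \cite{CD} and Davidson \cite{Dvd} does not do so through the inequality $G_3(k)\le G(3k)$, since it gives $G(9)\le44$ and $G(12)\le64$.

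\begin{thm}\label{main}
One has $G_3(3)\le10$ and $G_3(4)\le17$. Moreover, every sufficiently large $n\not\equiv0,15\pmod{16}$ is a sum of sixteen fourth powers of elements of $\mathscr C$.
\end{thm}

As $G_3(4)\ge G(4)$, it follows that $G_3(4)$ is $16$ or $17$. We are not able to decide which. The proof uses the identity
\begin{equation}\label{KW}
u^4+v^4+(u+v)^4=2(u^2+uv+v^2)^2,
\end{equation}
brought into the circle method by Kawada and Wooley \cite{KW}. Each application requires an even variable. With sixteen variables we need two applications, and this excludes the classes $0$ and $15$.

The argument has four parts. We first prove a sixth moment estimate for cubes which places on $\mathscr C\cap[1,N]$ a probability measure with atoms $O(N^{-0.9465})$. The exponent of \cite{Woo15} would not be enough for us. The proof applies the efficient differencing of Vaughan \cite{Vau89} to fractional moments, as in Wooley \cite{Woo95}, but it treats each level set separately and lets the modulus depend on the level. The use of level sets and of the fibres of $\alpha\mapsto m^3\alpha$, and the induction that removes common factors, follow Chow and Dietmann \cite{CD}.

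Second, we adapt the diminishing ranges of Davenport \cite{Dav} and Vaughan \cite{Vau86} to this measure. The resulting mean values cannot fall below a barrier equal to the square of the loss in density. Third, we pass this barrier by enlarging the range of just one of two conjugate variables, and then bounding the mean value in terms of itself. A related use of positivity occurs in \cite{Dvd}. Finally, the remaining loss is recovered on the minor arcs by the bilinear sum of Pliego \cite[Lemma 2.1]{Pli2}, which exploits the fact that $\mathscr C$ is closed under multiplication by cubes. We need his estimate in a wider range, and without loss on the major arcs.

Section \ref{s2} collects standard estimates, and Section \ref{s3} contains the sixth moment. The measure is constructed in Section \ref{s4}. Mean values are treated in Section \ref{s5} and the bilinear sum in Section \ref{s6}. Sections \ref{s7} and \ref{s8} deal with the major arcs and complete the case $k=3$. Fourth powers occupy Section \ref{s9}.

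Throughout, $k\in\{3,4\}$ and $e(x)=\exp(2\pi ix)$. Statements involving $\eps$ hold for every $\eps>0$, and those involving $\delta$ hold for some $\delta>0$. We describe weights in the language of random integers, writing $\PP$ and $\EE$ for probability and expectation. Summands are always independent, and $U'$ is an independent copy of $U$. We put
\[
\widehat U(\alpha)=\EE\,e(\alpha U),\qquad \cI(U)=\PP(U=U')=\int_0^1|\widehat U(\alpha)|^2d\alpha .
\]
Integrals without limits are over $[0,1)$.

\section{Auxiliary estimates}\label{s2}
Let $\grM(Q;n)$ be the set of $\alpha$ modulo $1$ with $|q\alpha-a|\le Q/n$ for some coprime $a,q$ with $1\le q\le Q$. Let $\kappa$ be the multiplicative function with
\[
\kappa(p)=p^{-1/2},\qquad \kappa(p^j)=p^{-\max(1,j/k)}\quad(j\ge2).
\]
We always write $q_0$ for the cube-full part of $q$. Then $q\kappa(q)^2=q_0\kappa(q_0)^2$, and the Euler products give
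\begin{equation}\label{kap}
\sum_{q\text{ cube-full}}q^{6/25}\kappa(q)^2\ll1,\qquad \sum_{q\le Q}q_0^{6/25}\kappa(q)^2\ll Q^\eps .
\end{equation}

Put $S(q,a,b)=\sum_{x=1}^qe((ax^k+bx)/q)$, where $(a,q)=1$. By \cite[Lemmas 4.3--4.5]{Vau}, there are $s,t\in\mathbb N$ with $q\mid st^k$ and
\begin{equation}\label{gauss}
q^{-1}S(q,a,0)\ll q^\eps s^{-1/2}t^{-1}\le q^\eps\kappa(q).
\end{equation}
We also have
\begin{equation}\label{gaussb}
S(q,a,b)\ll q^{1/2+\eps}(q,b)^{1/2}.
\end{equation}
Indeed, for $q=p^j$ the units contribute $O(p^{j/2})$, by Weil's bound or stationary phase. If $j\le k$, the multiples of $p$ contribute $p^{j-1}$ when $p^{j-1}\mid b$, and nothing otherwise. If $j>k$, they contribute $p^{k-1}S(p^{j-k},a,b/p^{k-1})$ when $p^{k-1}\mid b$, and nothing otherwise. Induction gives \eqref{gaussb}.

Let $f(\gamma)=\sum e(\gamma x^k)$, summed over an interval in $[0,O(X)]$. By Weyl's inequality and \cite[Theorem 4.1]{Vau}, either $f(\gamma)\ll X^{1-2^{1-k}+\eps}$, or there are coprime $a,q$ with $q\ll X$ and
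\begin{equation}\label{weyl}
f(\gamma)\ll q^{-1}|S(q,a,0)|\,X(1+X^k|\gamma-a/q|)^{-1/k}.
\end{equation}
If $x\asymp X$ throughout the interval, the exponent $-1/k$ may be replaced by $-1$.

If $1\le Q\le X\le n^{1/2}$, $R\ge1$ and $\alpha\notin\grM(Q;n)$, then $\alpha$ has a Dirichlet approximation with $Q<q\le n/Q$, and so
\begin{equation}\label{minsum}
\sum_{1\le l\le Rn/X}\min(X,\|\alpha l\|^{-1})\ll Rn^{1+\eps}Q^{-1}.
\end{equation}
Finally we record a form of Br\"udern's pruning lemma \cite{Bru}. If $|U|\le n^{O(1)}$, then orthogonality modulo $q$ and the divisor bound give
\begin{equation}\label{prune}
\int_{\grM(Q;n)}|\widehat U|^2\le\frac{2Q}{n}\sum_{q\le Q}\PP(q\mid U-U')\ll n^{\eps-1}\big(Q+Q^2\cI(U)\big).
\end{equation}

\section{A sixth moment estimate}\label{s3}
Let $L$ be a large fixed multiple of $7$, let $P$ be large and put $Y=P^{1/L}$. For $I\subseteq\{1,\dots,L\}$, let $\cD_I$ be the set of products $\prod_{i\in I}p_i$ of primes $p_i\in(2^{i-1}Y,2^iY]$. Put $D_I=|\cD_I|\asymp(Y/\log Y)^{|I|}$ and $\cD=\bigcup_{I\ne\emptyset}\cD_I$. The sums
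\[
g_I(\alpha)=D_I^{-1/2}\sum_{x\in\cD_I}e(\alpha x^3)
\]
satisfy
\begin{equation}\label{fac}
g_I(\alpha)=D_J^{-1/2}\sum_{m\in\cD_J}g_{I\setminus J}(m^3\alpha)\qquad(J\subseteq I).
\end{equation}
A \emph{dilate} is a function $g_I(u^3\alpha)$ with $u\in\cD_{I'}$ and $I'\cap I=\emptyset$. Implicit constants may depend on $L$. We write $A\lsim B$ for $A\ll Y^CB$ with $C$ independent of $L$.

Consider a sum $F(\alpha)=\sum_xc_xe(\alpha x^3)$ with $c_x\ge0$ and $\sum c_x^2\ll1$. Let $F_d$ be its subsum over the multiples of $d$. For a constant $K\ge1$ put
\[
\Omega=\Big\{\alpha:\ \sum_{d\in\cD}|F_d(\alpha)|^2\le K|F(\alpha)|^2\Big\}.
\]
Define also
\[
S_J(\beta)=D_J^{-1}\sum_{m\in\cD_J}\ \sum_{x\equiv y\,(m^3)}c_xc_y\,e\big(\beta(x^3-y^3)/m^3\big)\ge0,
\]
and let $T_J$ be the part of $S_J$ with $x\ne y$. Let $\psi_\lambda(z)$ equal $\lambda^{-1/2}|z|$ when $|z|^2\ge\lambda$, and $0$ otherwise.

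\begin{lem}\label{level}
Let $1\le j\le L$ and $M=Y^j$. Let $B(\lambda)=A_1\lambda^{-b_1}+A_2\lambda^{-b_2}$, where $A_1\ge1$, $A_2\ge0$ and $1\le b_i\le3$. Suppose that $\int S_J\psi_\lambda(g)\ll B(\lambda)$ for all dilates $g$, all $\lambda>0$ and all $J$ with $|J|=j$. Then for all dilates $g$ and all $\lambda>0$,
\[
\int_{\Omega\cap\{|g|^2\ge\lambda\}}|F|^2\ll B(\lambda/M).
\]
\end{lem}
\begin{proof}
Let $g(\alpha)=g_I(u^3\alpha)$, and use induction on $|I|$. If $|I|<j$, the set is empty unless $\lambda\le M$, and then the bound is trivial. Otherwise choose $J\subseteq I$ with $|J|=j$.

Let $\alpha\in\Omega$ satisfy $|g(\alpha)|^2\ge\lambda$. Only $O(1)$ elements $d\in\cD$ have $|F_d(\alpha)|>2^{-L-1}|F(\alpha)|$. Call $m\in\cD_J$ good if it is coprime to all of them. For good $m$, the subsum $F^{(m)}=\sum_{d\mid m}\mu(d)F_d$ over $(x,m)=1$ satisfies $|F^{(m)}(\alpha)|\ge|F(\alpha)|/2$.

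Expand $g$ by \eqref{fac}. By inclusion and exclusion, the $m$ that are not good contribute a signed sum of $O(1)$ terms $D_{J'}^{-1/2}g_{I\setminus J'}(d^3u^3\alpha)$, with $d\in\cD_{J'}$ and $\emptyset\ne J'\subseteq J$. If this contribution has modulus at least $\lambda^{1/2}/2$, then $|g_{I\setminus J'}(d^3u^3\alpha)|^2\gg\lambda D_{J'}$ for some such $d$. By induction, these $\alpha$ contribute
\[
\ll\sum_{J'}D_{J'}B(\lambda D_{J'}/M)\ll B(\lambda/M).
\]
For the other $\alpha$, the good $m$ contribute at least $\lambda^{1/2}/2$ in modulus. With $\nu=\lambda/(16D_J)$ it follows that
\[
|F(\alpha)|^2\le4D_J^{-1}\sum_{m\in\cD_J}|F^{(m)}(\alpha)|^2\,\psi_\nu\big(g_{I\setminus J}(u^3m^3\alpha)\big).
\]
Integrate the right side over all $\alpha$, and average the term indexed by $m$ over the fibres of $\beta=m^3\alpha$. This imposes the congruence $x^3\equiv y^3\pmod{m^3}$. A unit has at most $3^L$ cube roots modulo $m^3$, so Cauchy's inequality bounds the integral by
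\[
O\Big(\int S_J(\beta)\psi_\nu\big(g_{I\setminus J}(u^3\beta)\big)d\beta\Big)\ll B(\lambda/M).\qedhere
\]
\end{proof}

We apply the lemma when $F=g_I$, and when $F$ is the sum
\begin{equation}\label{Fg}
F(\alpha)=P^{-1/2}\sum_{x\in\Z}\exp(-x^2/P^2)\,e(\alpha x^3).
\end{equation}
Let $X=Y^{|I|}$ or $X=P$ respectively. If $x-y=hm^3$ and $x+y=z$, then
\begin{equation}\label{hz}
4(x^3-y^3)/m^3=h(3z^2+h^2m^6).
\end{equation}
A non-zero value $n$ of the right side arises from $O(|n|^\eps)$ triples $(h,z,m)$. Thus the Fourier coefficients of $T_J$ are $\lsim(MX)^{-1}$. Their sum is $\lsim X/M^3$, whence $\int T_J^2\lsim M^{-4}$.

Suppose now that $2\le b\le3$ and that
\begin{equation}\label{mom}
\int|g_I|^{2b}\lsim1\quad\text{for all }I.
\end{equation}
Then $\int\psi_\lambda(g)\le\int\psi_\lambda(g)^2\lsim\lambda^{-b}$ for each dilate $g$. By Schwarz's inequality we may take $B(\lambda)=Y^C(\lambda^{-b}+\lambda^{-b/2}M^{-2})$. Choosing $M$ within a factor $Y$ of $\lambda^{b/(b+4)}$, we obtain
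\begin{equation}\label{lev1}
\int_{\Omega\cap\{|g|^2\ge\lambda\}}|F|^2\lsim\lambda^{-4b/(b+4)}\qquad(1\le\lambda\le P).
\end{equation}

\begin{lem}
The estimate \eqref{mom} holds whenever $2\le b<b_0=(1+\sqrt{17})/2$.
\end{lem}
\begin{proof}
The case $b=2$ is Hua's lemma. Assume \eqref{mom}, and put $b'=1+4b/(b+4)$. Take $F=g=g_I$ and $K=1$. Dyadic summation of \eqref{lev1} gives $\int_\Omega|g_I|^{2b'}\lsim1$. Outside $\Omega$ we have $|g_I|^2\le\sum_d|F_d|^2$, and
\[
\Big\|\sum_{d\in\cD}|F_d|^2\Big\|_{b'}\le\sum_{\emptyset\ne J\subseteq I}\|g_{I\setminus J}\|_{2b'}^2 .
\]
Induction on $|I|$ therefore gives \eqref{mom} for $b'$. The iterates of $b\mapsto b'$ increase from $2$ to $b_0$, and H\"older's inequality covers the intermediate values.
\end{proof}

\begin{prop}\label{six}
Let $\xi>(\sqrt{17}-3)/7$, and let $L$ be large in terms of $\xi$. With $F$ as in \eqref{Fg} and $g=g_{\{1,\dots,L\}}$, one has
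\[
\Xi=\int|F|^2|g|^4\ll P^\xi .
\]
\end{prop}
\begin{proof}
Fix $b$ slightly less than $b_0$. Take $|J|=L/7$, so that $P=M^7$, and write $\grM(Q)=\grM(Q;M^{18})$. We begin by bounding $T_J$ in the manner of \cite[\S3]{Vau89}. By \eqref{hz} we have $T_J(\beta)=P^{-1}\sum_{h\ne0}A_hB_h$, where
\[
A_h=\sum_{z\equiv h\,(2)}\exp\Big(\frac{-z^2}{2P^2}\Big)e\Big(\frac{3\beta hz^2}4\Big),\quad
B_h=\frac1{D_J}\sum_{m\in\cD_J}\exp\Big(\frac{-h^2m^6}{2P^2}\Big)e\Big(\frac{\beta h^3m^6}4\Big).
\]
Terms with $|h|>YM^4$ are negligible, and $\sum_h|B_h|^2\ll M^4$. Weyl differencing and \eqref{minsum} show that
\begin{equation}\label{Ah}
\sum_{0<|h|\le YM^4}|A_h|^2\lsim M^{18}/Q\qquad(\beta\notin\grM(Q),\ Q\le P).
\end{equation}

We claim that $\sum_h|B_h|^2\lsim M^3$ for $\beta\notin\grM(P)$. Partial summation and \eqref{weyl} give the following fact. If $X\le P$ and $|\sum_h\exp(-h^2/X^2)e(\gamma h^3)|\ge A\ge Y^{1/3}X^{3/4}$, then there are integers $q\ge1$ and $l$ with
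\begin{equation}\label{W3}
q\le Y(X/A)^3,\qquad|q\gamma-l|\le YA^{-3}.
\end{equation}
On expanding $\sum_h|B_h|^2$, each pair $(m,m')$ yields such a sum with $X\asymp M^4$ and $\gamma=\beta v/4$, where $v=m^6-m'^6$. It suffices to show that this sum exceeds $YM^3$ in modulus for $\lsim M$ pairs $m\ne m'$.

Choose coprime $a,r$ with $r\le M^9$ and $|r\beta-a|\le M^{-9}$. Put $Z=1+M^{18}|\beta-a/r|$, so that $rZ>M^7$. For a pair as above, \eqref{W3} gives $q\ll Y^{-2}M^3$ and $|qv\beta-4l|\ll Y^{-2}M^{-9}$. Hence $|qva-4lr|<1$, so that $r\mid qv$ and $q|v|Z\ll M^9$. Since $|v|\gg M^5$, the divisor $r'=r/(r,q)$ of $r$ satisfies $r'\gg M^3$ and $r'\mid v$. Sorting by $w=(m,m')$, we find that the number of pairs for each $r'$ is
\[
\ll P^\eps\sum_{w\ll M}\frac Mw\Big(1+\frac{M(r',w^6)}{wr'}\Big)\lsim M,
\]
because $(r',w^6)/r'\le((r',w^6)/r')^{1/3}\ll(r,w)^2/M$. This proves the claim.

Cauchy's inequality now gives $T_J\lsim1$ outside $\grM(P)$. It also gives $T_J\lsim M^4Q^{-1/2}$ outside $\grM(Q)$ for $Q\le P$, and trivially $T_J\ll M^4$. Since $\psi_\lambda(z)\le|z|^2/\lambda$, a dyadic dissection and \eqref{prune} show that each dilate $g'$ satisfies
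\[
\int_{\grM(P)}|T_J|\psi_\lambda(g')\lsim\lambda^{-1}\max_{Q\le P}M^4Q^{-1/2}\cdot M^{-18}QP=\lambda^{-1}M^{-7/2}.
\]
So Lemma \ref{level} applies with $B(\lambda)=Y^C(\lambda^{-b}+\lambda^{-1}M^{-7/2})$. Combining it with \eqref{lev1}, and noting that $4b/(b+4)\ge b-1$, we get
\[
\lambda^2\int_{\Omega\cap\{|g|^2\ge\lambda\}}|F|^2\lsim\min(\lambda^{3-b},M^b\lambda^{2-b})+\lambda M^{-5/2}\le M^{b(3-b)}+\lambda M^{-5/2}.
\]
As $b(3-b)>1$, the $\alpha\in\Omega$ with $|g|^2\le Y^2P^{1/2}$ contribute $\lsim M^{b(3-b)}$ to $\Xi$.

For the remaining $\alpha$ we compare the underlying equations. This gives $\int|g|^6\ll(\log P)^L\Xi$, so the $\alpha$ with $|F|^2\le|g|^2/Y$ contribute $o(\Xi)$. By \eqref{W3}, the set where $|F|^2\ge\lambda\ge YP^{1/2}$ has measure $\lsim\lambda^{-3}$. By H\"older's inequality, the $\alpha$ with $|F|^2\ge YP^{1/2}$ therefore contribute $\lsim\Xi^{2/3}$. Lastly, a pair $(x,y)\ne(0,0)$ with $|x|,|y|\le P^2$ has $O(1)$ common divisors in $\cD$, and the other pairs have total weight $\sum c_xc_y\ll1/P\le1/|\cD|$. Hence the complement of $\Omega$ contributes at most
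\[
K^{-1}\sum_{d\in\cD}\int|F_d|^2|g|^4\ll K^{-1}\Big(\Xi+\int|g|^4\Big),
\]
with a constant independent of $K$. Taking $K$ large, we conclude that $\Xi\lsim M^{b(3-b)}$. Since $b_0(3-b_0)=\sqrt{17}-3$, the proposition follows.
\end{proof}

\section{The weights and their distribution}\label{s4}
From now on
\[
\theta=0.0535,
\]
which exceeds $(\sqrt{17}-3)/21=0.05348\ldots$. We fix $L$ so that Proposition \ref{six} holds with some $\xi<3\theta$.

Given a large $N$, put $P=N^{1/3}$ and let $T=x^3+y^3+z^3$. Here $x$ is uniform among the integers of a prescribed parity in $(P,2P]$, and $y,z$ are uniform in $\cD_{\{1,\dots,L\}}$. Then $N<T\le CN$ for a constant $C$, and $T$ has the parity of $x$. Proposition \ref{six} gives $\cI(T)\ll N^{\theta-1-\delta}$. Call a value \emph{popular} if $T$ takes it with probability exceeding $N^{\theta-1}$. Then $T$ is popular with probability $O(N^{-\delta})$. Let $X_N$ be $T$ conditioned on not being popular. We refer to $X_N^k$ as a \emph{power at scale $N$}, and put
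\[
F_N(\alpha)=\EE\,e(\alpha X_N^k).
\]
Every estimate below holds for either parity. Write $\Theta_N(u)=1$ for $u\le N^{1/3}$, and $\Theta_N(u)=N^\theta$ otherwise.

\begin{lem}\label{X}
The variable $X=X_N$ takes its values in $\mathscr C$ and has the following properties.
\begin{enumerate}
\item[(a)] Each value has probability $O(N^{\theta-1})$.
\item[(b)] If $Z\ge1$, $qZ\ll N$ and $I$ is an interval of length $O(N/Z)$, then
\[
\PP(X\equiv c\ (q),\ X\in I)\ll q^\eps\Theta_N(qZ)/(qZ).
\]
\item[(c)] If $(a,q)=1$, $Z=1+N^k|\beta|$ and $qZ\le N^{1/4}$, then $F_N(a/q+\beta)\ll(qZ)^{-\delta}$.
\item[(d)] As $N\to\infty$, the law of $(X,X/N)$ on $\prod_p\Z_p\times\mathbb R$ converges to a product measure. Its component at $p$ is the law of $x^3+y^3+z^3$, with $y,z$ uniform in $\Z_p^\times$ and $x$ uniform in $\Z_p$, or in the prescribed parity class if $p=2$.
\end{enumerate}
\end{lem}
\begin{proof}
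Part (a) holds by construction, and implies (b) when $qZ>P$. Suppose that $qZ\le P$. Each of $y,z$ lies in a given class modulo $q$ with probability $O(q^{\eps-1})$. This follows from the Brun--Titchmarsh theorem if $q\le Y^{1/2}$, and is trivial otherwise. Given $y,z$, the variable $x$ is confined to an interval of length $O(P/Z)$. By \eqref{gauss}, the congruence $x^3+y^3+z^3\equiv c\pmod q$ has $O(q^{2+\eps})$ solutions. This proves (b).

For (c), replace $X$ by $T$ at a cost of $O(N^{-\delta})$, fix $y,z$ and split $x$ into classes modulo $q$. The complete sum is $O(q^{1-1/(3k)+\eps})$ by \cite[Theorem 7.1]{Vau}, the integral is $O(P/Z)$, and the error is $O(qZ)$. Part (d) follows from the prime number theorem for progressions.
\end{proof}

For $t\mid q$ put $q_t=q/(q,t^k)$. Then $tq_t\le q$ and $t^{-1}q_t^{-1/2}\le\kappa(q)$. We shall use the following observation twice.
\begin{equation}\label{roots}
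\begin{gathered}
\text{If $(x,q)=t$ and $x^k$ is prescribed modulo $q$,}\\
\text{then $x$ lies in $O(q^\eps)$ classes modulo $tq_t$.}
\end{gathered}
\end{equation}

\begin{lem}\label{four}
Uniformly in $\beta$, the sum $\sum_{a=1}^q|F_N(a/q+\beta)|^4$ is $O(q^\eps\Theta_N(q))$ for $q\le N$, and $O(q^{6/25})$ for $q\le N^{6/5}$.
\end{lem}
\begin{proof}
Split $F_N$ according to $t=(X,q)$, and put $\pi_t=\PP(t\mid X)$. The piece indexed by $t$ is at most $\pi_t$ in modulus. By orthogonality, \eqref{roots} and Lemma \ref{X}, the sum of its fourth powers is
\[
\ll q^\eps\Theta_N(q)(1+q/N)\,\pi_t^3(q,t^k)/t .
\]
If $t\le N^{1/3}$, then $\pi_t^3(q,t^k)/t\ll q^\eps$. Otherwise $\pi_t\ll N^\theta/t$, and this factor is $O(qN^{3\theta-4/3})$. Both assertions follow. In the extreme case $q=N^{6/5}$ the total is $O(N^{0.281})$, while $q^{6/25}=N^{0.288}$.
\end{proof}

\section{Mean value estimates}\label{s5}
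We say that a random integer $U$ has \emph{excess $\Delta$ at scale $N$} if
\[
0\le U\ll N^k\qquad\text{and}\qquad\cI(U)\ll N^{\Delta-k+\eps}.
\]
By the divisor bound, $X_N^k-X_N'^{\,k}$ takes any non-zero value with probability $O(N^{2\theta-2+\eps})$. Hence
\begin{equation}\label{pair}
\cI(X_{N_1}^k+X_{N_2}^k)\ll(N_1N_2)^{\theta-1+\eps}.
\end{equation}
In particular, a sum of two powers at scale $N$ has excess $k-2+2\theta$.

\begin{lem}\label{dim}
Let $U$ have excess $\Delta$ at scale $N^c$. In parts {\rm(ii)} and {\rm(iii)}, suppose that the summands of $U$ include two powers at scales at least $N^{5/8}$. Then $X_N^k+U$ has excess $\Delta^*$ at scale $N$ in each of the following cases.
\begin{enumerate}
\item[(i)] $k=4$, $0.75\le c\le0.86$, $c(16-\Delta)\le12-4\theta$, and $\Delta^*=3+\theta-c(4-\Delta)$.
\item[(ii)] $k=4$, $0.75\le c\le(13-4\theta)/16$, $c\Delta\ge1/2$, and $\Delta^*=3+\theta-c(4-\Delta)$.
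\item[(iii)] $c=(k-1+2^{2-k})/k$ and $\Delta^*=\max\{2\theta,\ k-1+2\theta-c(k-\Delta)\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $n=N^{ck}=HN^{k-1}$, $\gamma=N^{c(\Delta-k)}$ and $\nabla_h(x)=(x+h)^k-x^k$. In a coincidence $X^k+U=X'^k+U'$ we have $X'=X+h$ with $h\ll H$. The terms with $h=0$ contribute $O(N^{\theta-1+\eps}\gamma)$, which is the bound asserted in (i) and (ii).

(i) This is Davenport's argument. After a dyadic decomposition, it suffices to consider a set $\mathcal U$ of $A$ values of $U$, each with probability $\asymp\pi$. Let $M_j$ count the solutions of
\[
u'-u=\text{the $j$-fold difference of $x^4$ with positive steps $h_1,\dots,h_j$},
\]
with $u,u'\in\mathcal U$, $h_1\ll H$ and $1\le x,h_2,h_3\ll N$. Cauchy's inequality, applied over $(h_1,u)$ and then over $(h_1,h_2,u)$, gives
\[
M_1^2\ll HA(M_1+M_2),\qquad M_2^2\ll HNA(M_2+M_3).
\]
The divisor bound gives $M_3\ll N^\eps A^2$. Hence $M_1\ll HN^{1/2}A+H^{3/4}N^{1/4+\eps}A^{5/4}$. Since $\pi A\ll1$ and $\pi^2A\ll N^\eps\gamma$, the terms with $h\ne0$ contribute
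\[
\ll N^{2\theta-2+\eps}\big(HN^{1/2}\gamma+H^{3/4}N^{1/4}\gamma^{3/4}\big).
\]
The hypotheses on $c$ make this $O(N^{\theta-1+\eps}\gamma)$.

For the other two parts, write $Z=1+n|\beta|$. We first show that
\begin{equation}\label{J}
\mathcal J=\sum_{q\le N^{3/4}}\kappa(q)^2\sum_{a=1}^q\int_{-1}^1Z^{-1}|\widehat U(a/q+\beta)|^2d\beta\ll N^\eps/n.
\end{equation}
By orthogonality, $\mathcal J\ll N^\eps n^{-1}\sum_qq_0\kappa(q_0)^2\,\PP(q\mid U-U')$. The event $U=U'$ is harmless, since $\cI(U)\ll1/N$ by \eqref{pair}. Otherwise the divisor bound removes the sum over $q/q_0$. Lemma \ref{four}, applied to the two given powers, shows that $\PP(q_0\mid U-U')\ll q_0^{6/25-1}$. Now \eqref{kap} yields \eqref{J}.

Choose smooth non-negative functions $\omega$ and $\omega_1$, compactly supported in $(0,\infty)$ and $\mathbb R$ respectively, which majorise the ranges of $x/N$ and $h/H$. Put
\[
E_h(\alpha)=\omega_1(h/H)\sum_x\omega(x/N)e(\alpha\nabla_h(x)).
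\]
By Lemma \ref{X}(a), the contribution of any set of $h$ is $\ll N^{2\theta-2}\int\sum_hE_h|\widehat U|^2$.

Let $\eta>0$ be small. Outside $\grM(N^{1-\eta};n)$, Weyl differencing and \eqref{minsum} give
\begin{equation}\label{Emin}
\sum_{h\ne0}|E_h(\alpha)|\ll HN^{1-2^{2-k}+\eta}.
\end{equation}
For $\alpha=a/q+\beta$ in $\grM(N^{1-\eta};n)$, Poisson summation gives $E_h=q^{-1}S_hJ(h)$ with negligible error, where
\[
S_h=\sum_{x=1}^qe(a\nabla_h(x)/q),\qquad J(h)=\omega_1(h/H)\int_0^\infty\omega(x/N)e(\beta\nabla_h(x))\,dx .
\]
Integration by parts gives $J(h)\ll N(1+N^{k-1}|\beta h|)^{-2}$.

(ii) The polynomial $\nabla_h(x)/h$ is cubic with leading coefficient $4$. The standard bounds for complete cubic sums therefore give $S_h\ll q^{1+\eps}(q,h)\min\{\kappa(q),q^{-1/3}\}$. Since $J(h)\ll NH/(|h|Z)$, on the major arcs we have
\[
\sum_{h\ne0}|E_h|\ll HN^{1+\eps}\min\{\kappa(q),q^{-1/3}\}Z^{-1}.
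\]
For $q>N^{3/4}$ this is within the bound \eqref{Emin}. For smaller $q$ we use Schwarz's inequality and \eqref{J}. The terms with $h\ne0$ thus contribute
\[
\ll N^{2\theta-1+\eta+\eps}H\big(N^{-1/4}\gamma+(\gamma/n)^{1/2}\big).
\]
As $\gamma n\ge N^{1/2}$ and $H\le N^{1/4-\theta}$, and $\eta$ is arbitrary, this proves (ii).

(iii) Here $H=N^{2^{2-k}}$. We have $S_h=q^{-1}\sum_{b=1}^q|S(q,a,b)|^2e(-bh/q)$. Poisson summation in $h$ therefore gives, on the major arcs and with negligible error,
\[
\sum_{h\in\Z}E_h=q^{-2}\sum_{b\in\Z}|S(q,a,b)|^2\int_{\mathbb R}J(h)e(-bh/q)\,dh .
\]
The integral is $O(HN/Z)$. Since $J^{(j)}\ll_jN(Z/H)^j$, the terms with $|b|>N^\eta qZ/H$ are negligible. By \eqref{gauss} and \eqref{gaussb},
\[
\sum_hE_h\ll HN^{1+\eps}\kappa(q)^2Z^{-1}+N^{1+\eta+\eps}.
\]
The first term matters only for $q\le H^{k/2}\le N^{3/4}$. By \eqref{Emin}, the second term bounds the sum on the minor arcs too. Now \eqref{J} gives $\cI(X_N^k+U)\ll N^{2\theta+\eta+\eps}(N^{-1}\gamma+N^{-k})$, as required.
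\end{proof}

\section{Minor arc estimates}\label{s6}
Let
\begin{equation}\label{MH}
N=M^3H,\qquad R=H^{2^{1-k}},\qquad R\le M\le H^{1/4}.
\end{equation}
Let $V=(p^3X_H)^k$, where $p$ is a uniformly random prime in $(M,2M]$, and put $W=\widehat V$. Then $V$ is the $k$-th power of an element of $\mathscr C$. Define $V^*$ and $W^*$ in the same way, with $X_H$ replaced by a uniformly random integer in $(H,CH]$. For $\alpha=a/q+\beta\in\grM(H;N^k)$ we write $Z=1+N^k|\beta|$.

\begin{lem}\label{W}
If $\alpha\notin\grM(H;N^k)$, then
\[
W^*(\alpha)\ll H^\eps/R,\qquad|W(\alpha)|^2\ll H^{\theta+\eps}/R .
\]
If $\alpha\in\grM(H;N^k)$, then
\[
W^*(\alpha)\ll H^\eps\Big(\frac{\kappa(q)}Z+\frac1R\Big),\qquad
|W(\alpha)|^2\ll(qZ)^\eps\Big(\frac{\kappa(q)^2}Z+\frac{\Theta_H(qZ)}M\Big).
\]
\end{lem}
\begin{proof}
Let $f(\gamma)$ be the mean of $e(\gamma x^k)$ over $H<x\le CH$, and put $\phi(x)=\EE_p\,e(\alpha p^{3k}x^k)$. Then $W^*(\alpha)=\EE_pf(\alpha p^{3k})$. By Cauchy's inequality and Lemma \ref{X}(a),
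\[
|W(\alpha)|^2\le\EE|\phi(X_H)|^2\ll H^\theta\,\EE_{p,p'}\big|f(\alpha(p^{3k}-p'^{3k}))\big|.
\]
Let $p'$ be $0$ or a prime in $(M,2M]$, and write $v=p^{3k}-p'^{3k}$. Both minor arc bounds will follow from
\begin{equation}\label{space}
\sum_{p\ne p'}|f(\alpha v)|\ll H^\eps M/R\qquad(\alpha\notin\grM(H;N^k)).
\end{equation}

Suppose that $|f(\alpha v)|>H^{2\eps}/R$. By \eqref{gauss} and \eqref{weyl} there are integers $b,s,t$ such that
\[
f(\alpha v)\ll H^\eps/(s^{1/2}tz),\qquad z=1+H^k|\alpha v-b/(st^k)|.
\]
Thus $s^{1/2}tz\ll RH^{-\eps}$. Fix $t$ and dyadic ranges $s\asymp S$, $z\asymp Z_0$ and $|p-p'|\asymp\Lambda$. Then $|v|\asymp B=\Lambda M^{3k-1}$. It suffices to show that $O(H^\eps S^{1/2}Z_0)$ primes $p$ occur.

The fractions $b/(sv)$ have denominators $O(SB)$, and lie within $O(t^kZ_0/(H^kB))$ of $t^k\alpha$. Since $S^{3/2}t^kB\ll R^kM^{3k}\le H^k$, the number of their distinct values is
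\[
\ll1+S^2Bt^kZ_0/H^k\ll S^{1/2}Z_0 .
\]
If a value has reduced denominator $r$, then $v$ is divisible by a divisor of $r$ of size $\gg r/S$. So this value arises from $O(H^\eps(1+\Lambda S/r))$ primes. This disposes of the values with $r\ge\Lambda S$. At most one value has $r<\Lambda S$, because $\Lambda^2S^2t^kZ_0\ll BR^4=o(H^kB)$. That value is also acceptable unless $r<\Lambda S^{1/2}/Z_0$. In the latter case $\alpha$ lies within $O(Z_0M/(\Lambda N^k))$ of a fraction with denominator $rt^k$. As
\[
rt^kZ_0M/\Lambda\ll MS^{1/2}t^k\ll MR^kH^{-\eps}\le H^{1-\eps},
\]
this places $\alpha$ in $\grM(H;N^k)$. We have proved \eqref{space}.

On the major arcs, the bound for $W^*$ follows by applying \cite[Theorem 4.1]{Vau} to each $p\nmid q$. To treat $W$, let $W_t$ be its part with $(X_H,q)=t$. Then
\[
|W_t|^2\le\PP(t\mid X_H)\,\EE\big[1_{(X_H,q)=t}|\phi(X_H)|^2\big].
\]
When $(x,q)=t$, write $ax^k/q=c/q_t$ and $u=(x/H)^k$. Then $\phi(x)=\Phi_c(u)$, where $\Phi_c(u)=\EE_p\,e(p^{3k}(c/q_t+\beta H^ku))$. By \eqref{roots} and Lemma \ref{X}(b), a given class $c$ modulo $q_t$ and a given interval for $u$ of length $1/Z$ occur with probability $O(q^\eps\Theta_H(tq_tZ)/(tq_tZ))$. By the Sobolev--Gallagher inequality, the last expectation is
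\[
\ll\frac{q^\eps\Theta_H(tq_tZ)}{tq_t}\sum_{c=1}^{q_t}\int_1^{C^k}\big(|\Phi_c(u)|^2+Z^{-2}|\Phi_c'(u)|^2\big)du\ll\frac{q^\eps\Theta_H(tq_tZ)}t\,\Pi .
\]
Here we have used orthogonality and a Fej\'er kernel, and $\Pi$ is the probability that $p^{3k}\equiv p'^{3k}\pmod{q_t}$ and $p-p'\ll M/Z$. We have
\[
\Pi\ll(qZ)^\eps\big((q_tZ)^{-1}+M^{-1}\big),
\]
by the Brun--Titchmarsh theorem if $q_tZ\le M^{1/2}$, and trivially otherwise. If $tq_tZ\le H^{1/3}$, then $\PP(t\mid X_H)\ll t^{\eps-1}$, and so $|W_t|^2\ll(qZ)^\eps(\kappa(q)^2/Z+1/M)$. Otherwise $tq_tZ>M$, and so $|W_t|^2\ll(qZ)^\eps H^\theta/M$. Summing over $t\mid q$ completes the proof.
\end{proof}

\section{The singular series and the singular integral}\label{s7}
Let $\grK(Q)$ be the union of the arcs $|\alpha-a/q|\le Q/n$ with $q\le Q$ and $(a,q)=1$.

\begin{lem}\label{limit}
Let $\Sigma$ and $U$ be independent random integers depending on a parameter $n\to\infty$, with $U=o(n)$. Suppose that the law of $(\Sigma,\Sigma/n)$ converges to a product measure $\prod_p\nu_p\times\nu_\infty$. Suppose also that
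\[
\sup_Q\limsup_{n\to\infty}\,n\int_{\grK(Q)}|\widehat\Sigma|<\infty,\qquad
\lim_{Q\to\infty}\limsup_{n\to\infty}\,n\int_{[0,1)\setminus\grK(Q)}|\widehat\Sigma\widehat U|=0 .
\]
Then $\nu_p$ and $\nu_\infty$ have continuous densities $\sigma_p$ and $\sigma_\infty$, and $\mathfrak S=\prod_p\sigma_p$ converges absolutely and uniformly. Moreover, uniformly in $m$,
\[
n\,\PP(\Sigma+U=m)=\sigma_\infty(m/n)\,\EE\,\mathfrak S(m-U)+o(1).
\]
\end{lem}
\begin{proof}
Put $\nu=\prod_p\nu_p$. For fixed $a,q,\gamma$ we have $\widehat\Sigma(a/q+\gamma/n)\to\widehat\nu(a/q)\widehat\nu_\infty(\gamma)$ and $\widehat U(a/q+\gamma/n)=\widehat U(a/q)+o(1)$. By the first hypothesis, $\widehat\nu$ is absolutely summable and $\widehat\nu_\infty$ is integrable. The assertions follow by Fourier inversion, on letting first $n$ and then $Q$ tend to infinity.
\end{proof}

In our applications $\nu_p$ is the image under a polynomial of Haar measure on a compact open set. Hence $\sigma_p(m)>0$ if $m$ is the value of the polynomial at a non-singular point of that set.

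\begin{lem}\label{local}
Let $s\ge2k+1$ and $m\in\Z_p$. Then $\sum_{i\le s}(x_i^3+y_i^3+z_i^3)^k=m$ has a non-singular solution with $x_i\in\Z_p$ and $y_i,z_i\in\Z_p^\times$, provided that $p$ is odd. For $p=2$ the same holds with the parities of the $x_i$ prescribed, provided that the number $r$ of odd $x_i$ is positive, and $m\equiv r$ modulo $2$ (if $k=3$) or modulo $16$ (if $k=4$).
\end{lem}
\begin{proof}
Take $(y_1,z_1)=(1,-1)$, so that the first term is $x_1^{3k}$. As $x_1$ runs over units, this covers $1+p\Z_p$ when $p\ge5$. For $k=3$ it covers $1+27\Z_3$ and $1+2\Z_2$, and for $k=4$ it covers $1+9\Z_3$ and $1+16\Z_2$. This settles $p=2$.

For odd $p$, the sums $x^3+y^3+z^3$ include $0,\pm1,\pm2$. When $p=3$, six cubes of these numbers cover all classes modulo $27$, and eight fourth powers cover all classes modulo $9$. When $p\ge5$, the Cauchy--Davenport theorem shows that $x^3+y^3+z^3$ takes at least $p-2$ values modulo $p$. Its $k$-th power therefore takes $l\ge\max\{2,(p-2)/k\}$ values. Since $2k(l-1)+1\ge p$, the last $s-1$ terms cover every class modulo $p$.
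\end{proof}

\section{Major arc contribution}\label{s8}
Let $V_1,V_2$ be variables as in Section \ref{s6} with $M=R$. Thus $H=N^{4/7}$ for $k=3$, and $H=N^{8/11}$ for $k=4$. Define $\rho_k$ by $H^\theta/M=N^{-\rho_k}$, so that
\[
\rho_3=\tfrac47(\tfrac14-\theta)>0.112,\qquad\rho_4=\tfrac8{11}(\tfrac18-\theta)=0.052 .
\]

\begin{prop}\label{rep}
Let $U_1,U_2$ have excesses $\Delta_1,\Delta_2$ at scale $N$, where $\Delta_1+\Delta_2<2\rho_k$. Suppose that the summands of $U_1+U_2+V_1+V_2$ can be regrouped as $\Sigma+U$, with the following properties.
\begin{enumerate}
\item $\Sigma$ has at least $2k+1$ summands, and at least one of them is odd. They are $V_1$, $V_2$, a power at scale $N$, four more powers at scales $N^c$ with $9/14\le c\le1$, and possibly further variables of the type $V$.
\item $U=o(N^k)$, and $U$ is constant modulo $2$ (if $k=3$) or $16$ (if $k=4$).
\end{enumerate}
Then every large integer in the class of $\Sigma+U$ to this modulus is a value of $\Sigma+U$, for a suitable $N$.
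\end{prop}
\begin{proof}
Let $\grN$ be the subset of $\grM(H;N^k)$ on which $\kappa(q)^2/Z\ge H^\theta/M$. Outside $\grN$, Lemma \ref{W} gives $|\widehat V_1\widehat V_2|\ll N^{\eps-\rho_k}$. By Schwarz's inequality,
\[
\int_{[0,1)\setminus\grN}|\widehat\Sigma\widehat U|\ll N^{\eps-\rho_k}\big(\cI(U_1)\cI(U_2)\big)^{1/2}\ll N^{-k-\delta}.
\]
On $\grN$ we have $|\widehat V_1\widehat V_2|\ll(qZ)^\eps\kappa(q)^2/Z$ and $qZ\le M^{k/2}\le N^{3/14}$. Apply Lemma \ref{X}(c) to the power at scale $N$, and Lemma \ref{four} to the other four powers. This gives
\[
\sum_{\substack{a=1\\(a,q)=1}}^q|\widehat\Sigma(a/q+\beta)|\ll q^{-\delta}\kappa(q)^2Z^{-1-\delta}.
\]
In view of \eqref{kap}, both integral conditions of Lemma \ref{limit} hold with $n=N^k$.

Convergence of the law follows from Lemma \ref{X}(d) and the prime number theorem for progressions. Multiplication by the cube of a unit preserves the $p$-adic laws in Lemma \ref{X}(d), so the variables $V$ have the same $p$-adic limits as the powers. By Lemma \ref{local} and compactness, $\mathfrak S\gg1$ on the class of $\Sigma$. Choose $u>0$ with $\sigma_\infty(u)>0$. For a large $m$ in the class of $\Sigma+U$, take $N^k=m/u$. Then $\PP(\Sigma+U=m)\gg1/m$.
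\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $k=3$]
A sum of two powers has excess $1.107$. Two applications of Lemma \ref{dim}(iii), with $c=5/6$, give three powers with excess $0.5295$, and then four powers with excess $2\theta=0.107<\rho_3$. Their scales are $N$, $N^{5/6}$, $N^{25/36}$ and $N^{25/36}$. Let $U_1,U_2$ be two such sums, and place in $\Sigma$ the variables $V_1,V_2$ and five powers of largest scale. Proposition \ref{rep} applies, and we may take either one or two variables to be odd. Hence $G_3(3)\le4+4+2=10$.
\end{proof}

\section{The case $k=4$}\label{s9}
We first show that \eqref{KW} is available inside $\mathscr C$.

\begin{lem}\label{schur}
There are $\gg N^{2-3\theta}$ pairs of odd integers $u,v\ll N$ with $u,v,u+v\in\mathscr C$.
\end{lem}
\begin{proof}
Let $T_1,T_2,T_3$ be the unconditioned variables of Section \ref{s4}, at scales $N,N,2N$, with $T_1,T_2$ odd and $T_3$ even. We apply Lemma \ref{limit} with $\Sigma=T_1+T_2-T_3$, $U=0$ and $n=N$. Write $\widehat T_i=f_ig_i^2$, where $f_i=\EE\,e(\alpha x^3)$ and $g_i=\EE\,e(\alpha y^3)$. By Hua's lemma, each of $f_i,g_i$ has eighth moment $O(N^{\eps-1})$.

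Outside $\grM(Y^{1/2};N)$ we have $f_1\ll N^{-\delta}$, so the integral of $|\widehat\Sigma|$ there is $O(N^{-1-\delta})$. On $\grM(Y^{1/2};N)$ we have $f_i\ll q^\eps\kappa(q)(1+N|\beta|)^{-1}$, and also
\[
\sum_{a=1}^q|g_1(a/q+\beta)|^2\le q\,\PP\big(y^3\equiv y'^3\ (q)\big)\ll q^\eps .
\]
Since $\sum q^\eps\kappa(q)^3$ converges, Lemma \ref{limit} applies. The triples $(1,1,-1)$, $(-1,1,-1)$ and $(0,1,-1)$ give a non-singular zero at every prime. The limiting density of $T_1/N$ is positive on an open interval, and $T_3/N$ has the same limit as $2T_1/N$, so $\sigma_\infty(0)>0$. Therefore $\PP(T_1+T_2=T_3)\gg1/N$.

Let $h_i$ be the part of $\widehat T_i$ coming from popular values. By positivity,
\[
\int|h_i|^4\le\int|h_i||\widehat T_i|^3\ll N^{-1-\delta}.
\]
Also $\int|\widehat T_j|^{8/3}\ll N^{\eps-1}$. By H\"older's inequality, the solutions in which some $T_i$ is popular have probability $o(1/N)$. Every other triple has probability $O(N^{3\theta-3})$, and the lemma follows.
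\end{proof}

The pairs in Lemma \ref{schur} yield $\gg N^{2-3\theta-\eps}$ distinct values $m=u^2+uv+v^2$. Choose $m$ uniformly among them. We call either of $2m^2$ and $8^4\cdot2m^2$ a \emph{block}. By \eqref{KW}, a block is a sum of three fourth powers of elements of $\mathscr C$. It is congruent to $2$ or $0$ modulo $16$ respectively. The difference of two copies of a block takes each non-zero value with probability $O(N^{6\theta-4+\eps})$, and vanishes with probability $O(N^{3\theta-2+\eps})$. By \eqref{pair},
\begin{equation}\label{block}
\text{a block plus two powers at scale $N$ has excess $6\theta=0.321$.}
\end{equation}

Lemma \ref{dim} cannot produce an excess below $2\theta$. The next lemma does so.

\begin{lem}\label{floor}
Let $U$ have excess $\Delta$ at scale $N$, and suppose that its summands include powers at scales $N$ and $N^{13/16}$. Let $4/7\le\tau\le2/3$, and let $V$ be as in Section \ref{s6} with $H=N^\tau$. Then $U+V$ has excess
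\[
\max\Big\{\Delta-\tau\Big(\frac14-2\theta\Big),\ \tau\Big(\theta+\frac18\Big)-\frac{1-\tau}6\Big\}.
\]
\end{lem}
\begin{proof}
Here $M=N^{(1-\tau)/3}$ and $R=H^{1/8}$, so \eqref{MH} holds and $M\le R^2$. Put $\cI=\cI(U+V)$. By Lemma \ref{X}(a), applied to $V$ but not to $V'$,
\[
\cI\ll H^\theta\,\PP(U+V^*=U'+V')\le H^\theta\int|W^*W||\widehat U|^2 .
\]
Let $\grN$ now be the subset of $\grM(H;N^4)$ on which $\kappa(q)/Z\ge1/R$. By Lemma \ref{W} and Schwarz's inequality, its complement contributes $O(H^\eps R^{-1}(\cI\,\cI(U))^{1/2})$ to the integral. Hence
\begin{equation}\label{self}
\cI\ll H^{2\theta-1/4+\eps}\cI(U)+H^\theta\int_{\grN}|W^*W||\widehat U|^2 .
\end{equation}

On $\grN$ we have $qZ\le H^{1/4}q_0^{1/2}\le H^{1/2}\le N^{1/3}$. Put $\Theta_1=\Theta_H(qZ)$ and $\Theta_2=\Theta_{N^{13/16}}(q)$. Using $1\le R\kappa(q)/Z$ in Lemma \ref{W}, and then Lemma \ref{four}, we obtain
\[
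|W^*W|\ll N^\eps RM^{-1/2}\Theta_1^{1/2}\kappa(q)^2Z^{-3/2},\qquad
\sum_{a=1}^q|\widehat U(a/q+\beta)|^2\ll N^\eps\Theta_2^{1/2}.
\]
We claim that $(\Theta_1\Theta_2)^{1/2}\le q_0^{1/5}$. If $q_0\le H^{1/6}$, then $qZ\le H^{1/3}$, and both factors are $1$. If $H^{1/6}<q_0\le N^{1/5}$, then $q\le N^{4/15}\le N^{13/48}$, so that $\Theta_2=1$, while $\Theta_1^{1/2}\le q_0^{3\theta}$. If $q_0>N^{1/5}$, then $(\Theta_1\Theta_2)^{1/2}\le N^{\theta(1/3+13/32)}\le N^{1/25}$. This proves the claim.

By \eqref{kap}, the integral in \eqref{self} is therefore $O(RM^{-1/2}N^{\eps-4})$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $k=4$]
We construct two sums. For the first, start from \eqref{block} at scale $N^{13/16}$. Lemma \ref{dim}(iii) adds a power at scale $N$ and gives excess $0.118$. Lemma \ref{floor} with $\tau=4/7$ then gives a sum $U_1$ of seven fourth powers with excess
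\[
\max\{0.118-\tfrac47(0.143),\ \tfrac47\theta\}<0.037 .
\]

For the second, start from two powers, with excess $2.107$, and apply Lemma \ref{dim} five times as follows. Each excess has been rounded upwards.
\[
\begin{array}{l|ccccc}
\text{number of powers}&3&4&5&6&7\\ \hline
\text{part of Lemma \ref{dim}}&\text{(i)}&\text{(i)}&\text{(ii)}&\text{(ii)}&\text{(iii)}\\
c&0.8483&0.8099&0.7991&0.7991&0.8125\\
\Delta^*&1.4477&0.9864&0.6454&0.3729&0.1600
\end{array}
\]
In the first two steps $c(16-\Delta)\le11.786=12-4\theta$, and in the next two $c\Delta>1/2$. Any two consecutive values of $c$ have product exceeding $5/8$, so the condition on scales holds in the last three steps. Lemma \ref{floor} with $\tau=2/3$ now gives a sum $U_2$ of eight fourth powers with excess
\[
\max\{0.16-\tfrac23(0.143),\ \tfrac23\theta+\tfrac1{36}\}<0.065 .
\]

Since $0.037+0.065<0.104=2\rho_4$, we may apply Proposition \ref{rep} to $U_1+U_2+V_1+V_2$. We place in $\Sigma$ the four variables of type $V$ and five powers of largest scale. The whole sum consists of $7+8+2=17$ fourth powers of elements of $\mathscr C$. Fourteen of them have parities at our disposal, and the block is congruent to $0$ or $2$ modulo $16$ as we please. So the sum can be made congruent to any of $1,\dots,16$ modulo $16$, with an odd term in $\Sigma$. This proves that $G_3(4)\le17$.

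Finally, replace $U_2$ by a second sum of the same shape as $U_1$. There are now sixteen fourth powers, namely two blocks and ten others. Their sum can be made congruent to any of $1,\dots,14$ modulo $16$, and Proposition \ref{rep} gives the last assertion of the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bru} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.
\bibitem{CD} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.
\bibitem{Dav} H. Davenport, \emph{On Waring's problem for fourth powers}, Ann. of Math. \textbf{40} (1939), 731--747.
\bibitem{Dvd} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.
\bibitem{KW} K. Kawada and T. D. Wooley, \emph{Sums of fourth powers and related topics}, J. Reine Angew. Math. \textbf{512} (1999), 173--223.
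\bibitem{Pli1} J. Pliego, \emph{On Waring's problem in sums of three cubes}, arXiv:2010.14536.
\bibitem{Pli2} J. Pliego, \emph{On Waring's problem in sums of three cubes for smaller powers}, arXiv:2010.14559.
\bibitem{Vau86} R. C. Vaughan, \emph{On Waring's problem for smaller exponents}, Proc. London Math. Soc. (3) \textbf{52} (1986), 445--463.
\bibitem{Vau89} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.
\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.
\bibitem{Woo95} T. D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.
\bibitem{Woo15} T. D. Wooley, \emph{Sums of three cubes, II}, Acta Arith. \textbf{170} (2015), 73--100.
\end{thebibliography}
\end{document}
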